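\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\Sc}{\mathcal S}
\newcommand{\e}{\epsilon}
\newcommand{\sech}{\operatorname{sech}}

\begin{document}

\begin{center}
{\bf Stein's Method and the Baik-Deift-Johansson Theorem}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf Running head: Stein's Method and the First Row}
\end{center}

{\bf Abstract}: We prove by Stein's method that the first row of a random
partition has Tracy-Widom fluctuations, for Plancherel measure and for every
one of its Jack deformations. The argument works at fixed size $n$. It gives
the sharp error term $n^{-1/3}$, an explicit first correction, and an
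expansion to all orders. It starts from the two halves of Fulman's
exchangeable pair, which identify the distribution function of the first row
with the chance that a single finite queue never overflows.

\begin{center}
2020 Mathematics Subject Classification: 60C05 (primary), 05E05, 60B20
(secondary)
\end{center}

\begin{center}
Key words and phrases: Stein's method, Plancherel measure, Jack measure,
longest increasing subsequence, Tracy-Widom distribution.
\end{center}

\section{Introduction}

Stein's method measures the distance from a random variable to a limit law by
testing it against an operator attached to that law. Fulman \cite{Fu1} brought
the method to Plancherel measure. He built an exchangeable pair by adding a
box to a partition and then removing one, and used it to put an error term in
Kerov's central limit theorem. His stated long term aim was to treat the first
row in the same way, with bounds on its distance to the Tracy-Widom law, and
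he predicted that the same pair would do the job. This paper carries out that
program, for all values of the Jack parameter.

We begin with the measures. Fix $\alpha>0$. Jack measure gives a partition
$\lambda$ of $n$ the probability
\[ M_n(\lambda)=\frac{\alpha^n n!}{j_\lambda},\qquad
j_\lambda=\prod_{s\in\lambda}(\alpha a(s)+l(s)+1)(\alpha a(s)+l(s)+\alpha), \]
where $a(s)$ and $l(s)$ count the boxes to the right of $s$ and below $s$. For
$\alpha=1$ this is Plancherel measure, and the first row $\lambda_1$ is
distributed as the length of the longest increasing subsequence of a uniform
permutation. Let $F_\beta$ be the Tracy-Widom distribution function with
parameter $\beta>0$, normalized as in \cite{RRV}.

\begin{theorem}[\cite{BDJ}] \label{bdj}
If $\alpha=1$, then $P(\lambda_1\le 2\sqrt n+tn^{1/6})\to F_2(t)$ for all
real $t$.
\end{theorem}

Here is what is known beyond Theorem \ref{bdj}. The cases $\alpha=2,1/2$
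correspond to fixed point free involutions and are in \cite{BR}. The limit
$F_{2/\alpha}$ for general $\alpha$ was proposed in \cite{DF}, and Guionnet
and Huang \cite{GH} proved it for $2/\alpha\ge1$. When $n$ is replaced by a
Poisson variable, the first row is tied to the hard edge of random matrix
theory \cite{BF}, and the passage from the hard to the soft edge holds for all
$\beta$ \cite{RR1}. See \cite{Xu} for a related Jack measure.

Error terms at fixed $n$ have been harder to obtain. For $\alpha=1$, Baik and
Jenkins \cite{BJ} found the first correction in the Poissonized model, but
monotone de-Poissonization leaves an error $n^{-1/6}\sqrt{\log n}$. Forrester
and Mays \cite{FM} conjectured a correction of order $n^{-1/3}$. Bornemann
\cite{Bo1}, \cite{Bo2} derived complete expansions for permutations and
involutions, subject to a hypothesis on the complex zeros of the generating
functions. Unconditional fixed size estimates for $\alpha=1$ appear in recent
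work of Xia \cite{X} on log-concavity. All of these error estimates rest on
determinantal or Pfaffian formulas. We know of no published error term for
$\alpha\notin\{1/2,1,2\}$, where such formulas are not available.

Our main result is the following. Throughout the paper $\beta=2/\alpha$ and
$F=F_\beta$.

\begin{theorem} \label{main}
Fix $\alpha>0$. For integers $n\ge1$ and $m$ put
\[ N=\alpha n,\qquad t=t(m)=\frac{\alpha(m+1)-1-2\sqrt N}{N^{1/6}}. \]
There are Schwartz functions $Q_2,Q_3,\ldots$, depending only on $\alpha$,
such that for every $J\ge2$ and all $n,m$,
\[ \Big|P(\lambda_1\le m)-F(t)-\sum_{j=2}^J Q_j(t)N^{-j/6}\Big|
\le C(\alpha,J)\,N^{-(J+1)/6}. \]
Moreover
\[ Q_2(t)=-\frac{t^2}{60}F'(t)-\frac{3\alpha}{5}F''(t),\qquad Q_3=0. \]
\end{theorem}

Since $\int Q_2<0$, the distance $\sup_m|P(\lambda_1\le m)-F(t(m))|$ has exact
order $n^{-1/3}$. For $\alpha=1$ the function $Q_2$ is the correction found by
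Bornemann, and no hypothesis is needed here. We do not assign numerical values
to the constants. Nor do we prove that all $Q_j$ of odd index vanish, or that
every $Q_j$ is a combination of derivatives of $F$, as \cite{Bo1} would
suggest.

Theorem \ref{main} comes from an exact identity. Fix $m\ge1$ and consider a
queue in state $(n,k)$, with $n$ customers still to arrive and $k$ customers
present. It jumps
\begin{equation} \label{queue}
\begin{aligned}
(n,k)&\to(n-1,k+1)&&\text{at rate } n,\\
(n,k)&\to(n,k-1)&&\text{at rate } \alpha k(m+1-k).
\end{aligned}
\end{equation}
The queue {\it overflows}, and stops, if $k$ reaches $m+1$. Let $q(n,k)$ be
the chance that it never overflows when started at $(n,k)$.

\begin{theorem} \label{exact}
For all $\alpha>0$ and $n,m\ge1$, Jack measure satisfies
$P(\lambda_1\le m)=q(n,0)$.
\end{theorem}

For example, take $\alpha=1$, $n=3$ and $m=2$. An overflow needs three
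arrivals in a row, which has chance $1\cdot\frac24\cdot\frac13=\frac16$.
Indeed one permutation of three symbols is increasing. In general the largest
service rate is about $\alpha m^2/4$, so the threshold is
$m\approx2\sqrt{n/\alpha}$. Near it the queue looks like the diffusion in the
following theorem, which supplies our Stein operator
\[ \A=\partial_x+\alpha\partial_w^2+(x-w^2)\partial_w. \]

\begin{theorem}[\cite{RRV}; \cite{BV}, Theorem 1.7] \label{bv}
Let $d\xi_s=\sqrt{2\alpha}\,dB_s+(s-\xi_s^2)\,ds$ for $s\ge x$, with
$\xi_x=w$. Almost surely, either $\xi$ explodes to $-\infty$ in finite time or
$\xi_s\sim\sqrt s$. The probability $H(x,w)$ of no explosion satisfies
$\A H=0$, and $F(x)=\lim_{w\to\infty}H(x,w)$.
\end{theorem}

Several ingredients have precedents. Comparing generators, and iterating
Stein's equation to get an expansion, are ideas of Barbour \cite{Ba1},
\cite{Ba2}. Theorem \ref{exact} is a fixed size counterpart of the hard edge
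diffusion of Ram\'{\i}rez and Rider \cite{RR1}, \cite{RR2}. It is also a
relative of the linear systems of size $m+1$ that Forrester and Wei \cite{FW}
give for the generating function. What matters here is that the recursion at
fixed $n$ is a Markov chain, so that no de-Poissonization is required. Writing
$\A$ in an angular variable is familiar from numerical work \cite{TZ}.

The paper is arranged as follows. Section \ref{pair} recalls the exchangeable
pair and derives Theorem \ref{exact} from it. Section \ref{stein} solves
Stein's equation for $\A$ and bounds the solution. Section \ref{proof} proves
Theorem \ref{main}. Section \ref{moments} deduces a local limit theorem and
expansions of the mean and variance.

\section{Jack polynomials and exchangeable pairs} \label{pair}

Let $p_1,p_2,\ldots$ be the power sums and let
$\partial_i=\partial/\partial p_i$. The {\it content} of the box in row $i$
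and column $j$ is $\alpha(j-1)-(i-1)$. Let $W(\lambda)$ be the sum of the
contents of the boxes of $\lambda$. For $\alpha=1$ it is ${n\choose2}$ times
the character ratio on a transposition. If $\Lambda$ is $\lambda$ with one box
added, $c(\Lambda/\lambda)$ denotes the content of that box.

We use four standard facts about the Jack polynomials $J_\lambda$ (\cite{Sta};
\cite{M}, Section VI.10).
\begin{enumerate}
\item They form an orthogonal basis for the inner product
$\langle p_\rho,p_\sigma\rangle=\delta_{\rho\sigma}z_\rho\alpha^{\ell(\rho)}$,
with $\langle J_\lambda,J_\lambda\rangle=j_\lambda$. The coefficient of
$p_1^{|\lambda|}$ in $J_\lambda$ is $1$.
\item The product $p_1J_\lambda$ is a nonnegative combination of those
$J_\Lambda$ for which $\Lambda$ is $\lambda$ with one box added.
\item $\Delta J_\lambda=W(\lambda)J_\lambda$, where
\[ \Delta=\frac\alpha2\sum_{i,j}ij\,p_{i+j}\partial_i\partial_j
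+\frac12\sum_{i,j}(i+j)p_ip_j\partial_{i+j}
+\frac{\alpha-1}2\sum_i i(i-1)p_i\partial_i. \]
\item $\sum_{k\ge0}J_{(k)}\frac{y^k}{\alpha^kk!}
=\exp\big(\sum_{j\ge1}\frac{p_jy^j}{\alpha j}\big)$.
\end{enumerate}
The adjoint of multiplication by $p_1$ is $\alpha\partial_1$. Hence facts (1)
and (2) define transition probabilities, for adding and for removing a box, by
\[ p_1J_\lambda=\sum_\Lambda p^\uparrow(\lambda,\Lambda)J_\Lambda,\qquad
\partial_1J_\Lambda=|\Lambda|\sum_\lambda
p^\downarrow(\Lambda,\lambda)J_\lambda. \]
Fact (1) also gives $p_1^n=\sum_\lambda M_n(\lambda)J_\lambda$, so $n$ up steps
from the empty partition produce Jack measure. An up step followed by a down
step is the exchangeable pair $(\lambda,\lambda^*)$ of \cite{Fu1}, \cite{Fu2}.

We will need the commutators
\[ R=\Delta p_1-p_1\Delta=\alpha\sum_j j\,p_{j+1}\partial_j,\qquad
S=\partial_1\Delta-\Delta\partial_1=\sum_j(j+1)p_j\partial_{j+1}. \]
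Both are derivations. By fact (3),
\begin{equation} \label{RS}
RJ_\lambda=\sum_\Lambda p^\uparrow(\lambda,\Lambda)c(\Lambda/\lambda)J_\Lambda,
\qquad
SJ_\Lambda=|\Lambda|\sum_\lambda
p^\downarrow(\Lambda,\lambda)c(\Lambda/\lambda)J_\lambda.
\end{equation}

The next lemma is known (\cite{K}, \cite{Fu2}). Its two parts combine to give
the linearity condition
$E(W(\lambda^*)\mid\lambda)=(1-\frac2{n+1})W(\lambda)$ on which \cite{Fu1} is
based. We will use them separately.

\begin{lemma} \label{means}
$\sum_\Lambda p^\uparrow(\lambda,\Lambda)c(\Lambda/\lambda)=0$ and
$|\Lambda|\sum_\lambda p^\downarrow(\Lambda,\lambda)c(\Lambda/\lambda)
=2W(\Lambda)$.
\end{lemma}

\begin{proof}
Set $p_1=1$ and $p_i=0$ for $i\ge2$ in (\ref{RS}). Every Jack polynomial then
becomes $1$. Also $Rf$ becomes $0$, while $Sf$ and $2\Delta f$ both become
$2\partial_2f$.
\end{proof}

Fix $m\ge1$. Let $\Phi$ be the linear functional with $\Phi(J_\lambda)=1$ if
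$\lambda_1\le m$, and $\Phi(J_\lambda)=0$ otherwise. A single step can cross
the boundary of the event $\lambda_1\le m$ only through the box $(1,m+1)$,
whose content is $\alpha m$. So a step weighted by $\alpha m-c$ never crosses
it. This gives the following identities.

\begin{lemma} \label{ident}
If $f$ is homogeneous of degree $d$, then
\begin{align}
\Phi(\alpha m\,p_1f-Rf)&=\alpha m\,\Phi(f), \label{up}\\
\Phi(\alpha m\,\partial_1f-Sf)&=\Phi(\alpha md\,f-2\Delta f). \label{down}
\end{align}
\end{lemma}

\begin{proof}
Take $f=J_\mu$. By (\ref{RS}), each left side is a sum over the neighbors
$\nu$ of $\mu$, in which $\Phi(J_\nu)$ is multiplied by $\alpha m-c$. In every
term either $\Phi(J_\nu)=\Phi(J_\mu)$ or $c=\alpha m$. We may therefore replace
$\Phi(J_\nu)$ by $\Phi(J_\mu)$ throughout, and then apply Lemma \ref{means}.
\end{proof}

Theorem \ref{exact} is the case $k=0$ of the next result.

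\begin{prop} \label{spike}
Let $0\le k\le m+1$. The chance that $n$ up steps from the one row partition
$(k)$ end at a partition with first row at most $m$ is $q(n,k)$.
\end{prop}

\begin{proof}
Write $g_k=J_{(k)}$. The chance in question is $\phi(n,k)=\Phi(p_1^ng_k)$.
Clearly $\phi(n,m+1)=0$, and $\phi(0,k)=1$ for $k\le m$.

A one row partition has one removable box, so
\[ \partial_1g_k=kg_{k-1},\qquad Sg_k=\alpha k(k-1)g_{k-1},\qquad
2\Delta g_k=\alpha k(k-1)g_k. \]
Let $G$ be the series in fact (4). Then
$RG=G\sum_jp_{j+1}y^j=\alpha\partial_yG-p_1G$, which says that
$Rg_k=g_{k+1}-p_1g_k$. Finally $Rp_1=\alpha p_2$ and $Sp_1=0$, and
\[ \Delta(p_1^ng_k)=p_1^n\Delta g_k+np_1^{n-1}Rg_k
+{n\choose2}\alpha p_2p_1^{n-2}g_k. \]

Let $n\ge1$ and $k\le m$, and abbreviate
\[ \phi=\phi(n,k),\quad \phi^+=\phi(n-1,k+1),\quad \phi^-=\phi(n,k-1). \]
Put $Z=(n-1)\Phi(\alpha p_2p_1^{n-2}g_k)$, with $Z=0$ if $n=1$. Equation
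(\ref{up}) for $f=p_1^{n-1}g_k$ reads
\[ \alpha m\,\phi(n-1,k)=\alpha m\,\phi-Z-(\phi^+-\phi). \]
Equation (\ref{down}) for $f=p_1^ng_k$ reads
\begin{multline*}
\alpha mn\,\phi(n-1,k)+\alpha k(m+1-k)\phi^-\\
=\alpha mn\,\phi+\alpha k(m+1-k)\phi-nZ-2n(\phi^+-\phi).
\end{multline*}
Subtract $n$ times the first equation from the second. Both $Z$ and
$\phi(n-1,k)$ cancel, leaving
\[ n(\phi^+-\phi)+\alpha k(m+1-k)(\phi^--\phi)=0. \]
The function $q$ satisfies the same recursion and has the same boundary
values. So $\phi=q$, by induction on $n$ and then on $k$.
\end{proof}

\section{Solving Stein's equation} \label{stein}

In this section we solve $\A f=g$ in a class of functions that is stable under
the operations used later. From now on $C,c$ are positive constants that may
change from line to line. They may depend on $\alpha$, and on the functions
and indices under discussion.

Put $z=w+\sqrt{x_+}$. For $x>0$ the unstable zero of the drift $x-w^2$ is at
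$z=0$. Define
\[ \sigma(z)=\frac1{1+e^{-z}},\qquad \omega(x)=e^{-\sqrt{|x|}/4},\qquad
V(x,w)=\omega(x)\sigma(z)+1_{\{x>0\}}\sech z. \]
Note that $V\le\min(2,3e^z)$. Also $V$ changes by a bounded factor when $x$
and $w$ change by at most $1$.

Call a function $f$ on $\mathbb R^2$ {\it controlled} if
$|f|\le C(1+|x|)^CV^\gamma$ for some $C$ and some $0<\gamma\le1$. If $f$ is
controlled then so is $w_-f$, as one sees by halving $\gamma$. We write $\tau$
for the explosion time of $\xi$, and $E$ for expectation given $\xi_x=w$.

\begin{lemma} \label{green}
If $g$ is measurable and controlled, then $E\int_x^\tau|g(s,\xi_s)|\,ds$ is a
controlled function of $(x,w)$.
\end{lemma}

\begin{proof}
We may take $g=(1+|x|)^pV^\gamma$. We construct a supersolution on each side
of a large constant $x_0$.

Suppose first that $x\ge x_0$. Put $b=x-w^2=z(2\sqrt x-z)$. For a function
$\psi$ of $z$,
\[ \A\psi=\Big(b+\frac1{2\sqrt x}\Big)\psi'+\alpha\psi''. \]
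In particular $|\A\sigma|\le C(1+|b|)e^{-|z|}$.

If $z\le\sqrt x$, then $b$ has the sign of $z$ and $|b|\ge\sqrt x\,|\tanh z|$.
So for $x_0$ large,
\begin{align*}
\frac{\A\sech z}{\sech z}
&\le-|b\tanh z|+\alpha(2\tanh^2z-1)+\frac1{2\sqrt x}\\
&\le-\frac12|b\tanh z|-\frac\alpha2.
\end{align*}
Half of this negative term absorbs $\omega\A\sigma$. For $|z|\le1$ this is
because $\omega\sqrt x\to0$, and for $|z|\ge1$ it is because $\omega\to0$.
Therefore
\[ \A V\le-\frac\alpha4\sech z-\frac{\omega\sigma}{8\sqrt x}. \]
If $z\ge\sqrt x$, then $|b|\le z^2$ and $V\asymp\omega$. Here
$|\A\sech z|+|\A\sigma|\le Ce^{-\sqrt x/2}$, so the term
$\omega'\sigma=-\omega\sigma/(8\sqrt x)$ dominates.

In both cases $\A V\le-cx^{-1/2}V$. By concavity,
$\A V^\gamma\le-c\gamma x^{-1/2}V^\gamma$. After increasing $x_0$, the function
$U=x^{p+1}V^\gamma$ thus satisfies $\A U\le-x^pV^\gamma$. It\^o's formula and
Fatou's lemma bound the expected integral by $CU$.

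Now suppose that $x\le x_0$. Choose a smooth $\ell$ with $\ell'>0$, equal to
$e^w$ for $w\le0$ and to $3-1/w$ for $w\ge1$. Then
\[ |\ell''|\le C\ell'\le C^2\ell,\qquad (1+w^2)\ell'\ge c\ell, \]
and $V\asymp\omega\ell$ on this half plane. Since
$\A\ell\le(C+x-w^2)\ell'$, there are positive constants $x_1,c_1,C_1$ such that
$\A\ell^\gamma\le-c_1\ell^\gamma$ for $x\le-x_1$, and
$\A\ell^\gamma\le C_1\ell^\gamma$ for $x\le x_0$.

Choose a smooth $\theta(x)>0$ which equals $|x|^p\omega^\gamma$ near $-\infty$,
has $\theta'/\theta\le c_1/2$ for $x\le-x_1$, and has
$\theta'/\theta\le-C_1-1$ on $[-x_1,x_0]$. Then $U=\theta\ell^\gamma$ is
comparable to $g$ and satisfies $\A U\le-cU$. Hence the expected integral up to
time $x_0$, and also $E[U(x_0,\xi_{x_0});\tau>x_0]$, are at most $CU(x,w)$.
The Markov property at time $x_0$ and the first case finish the proof.
\end{proof}

\begin{lemma} \label{fk}
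Let $v$ be smooth, with $(1+w^2)^{-r}v$ controlled for some $r$. Suppose that
$\A v-\nu v=h$, where $\nu\ge0$ is continuous and $h$ is controlled. Then
$|v|\le E\int_x^\tau|h(s,\xi_s)|\,ds$. In particular $v$ is controlled.
\end{lemma}

\begin{proof}
The drift of $\xi$ at time $s$ is at most $s$. So the supremum of $\xi$ up to
time $T$ has a Gaussian upper tail, and the moments of its positive part grow
polynomially in $T$. Also $v\to0$ as $w\to-\infty$, locally uniformly in $x$.
Apply It\^o's formula to $v(s,\xi_s)\exp(-\int\nu)$, stopped at time $T$ or
when $|\xi|=L$, and let $L\to\infty$. This gives
\[ |v(x,w)|\le E\big[|v(T,\xi_T)|;\tau>T\big]+E\int_x^\tau|h(s,\xi_s)|\,ds. \]
By Cauchy-Schwarz, the square of the first term is at most
$CT^CE[V^\gamma(T,\xi_T);\tau>T]$ for some $\gamma>0$ and all large $T$. Lemma
\ref{green} shows that this is integrable in $T$. So it tends to $0$ along a
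sequence.
\end{proof}

The queue starts at a large value of $w$, so we need regularity at $w=\infty$.
Let $\varphi=\arctan w$ and $D=\partial_\varphi=(1+w^2)\partial_w$. Let $\Sc$ be
the space of smooth $f$ such that $\partial_x^iD^jf$ is controlled for all
$i,j\ge0$.

The space $\Sc$ is closed under $\partial_x$ and $D$. It is also closed under
multiplication by $x$, and by smooth functions of $\varphi\in[-\pi/2,\pi/2]$.
Hence it is closed under $\partial_w$, $w\partial_w$ and $w^2\partial_w$. Since
$V\le C\omega$ for $w\ge0$, every $f\in\Sc$ is a smooth function of $(x,1/w)$
for $0\le1/w\le1$. In these coordinates each of its derivatives is
$O(e^{-c\sqrt{|x|}})$.

\begin{prop} \label{solve}
For each $g\in\Sc$ there is a unique $f\in\Sc$ with $\A f=g$, namely
$f=-E\int_x^\tau g(s,\xi_s)\,ds$.
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{fk}. The stated $f$ is controlled by Lemma
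\ref{green}. By the Markov property, on each bounded rectangle it solves a
Dirichlet problem for $\A f=g$ with bounded data. So it is smooth. Write
$v_{ij}=\partial_x^i\partial_w^jf$. We improve the bounds on $f$ in three
steps.

First fix $(x,w)$ and put $r=1+|x|+w^2$. Rescale the rectangle
$[x,x+r^{-2}]\times[w-r^{-1},w+r^{-1}]$ to unit size. The rescaled equation is
uniformly parabolic, and its coefficients and their derivatives are bounded
independently of $(x,w)$. The interior Schauder estimates \cite{Kr} show that
$(1+w^2)^{-C}v_{ij}$ is controlled for some $C=C(i,j)$. In particular
$w_-v_{ij}$ is controlled.

Second, differentiating the equation gives
\[ (\A-2jw_+)v_{ij}=\partial_x^i\partial_w^jg-i\,v_{i-1,j+1}
+j(j-1)v_{i,j-1}-2jw_-v_{ij}. \]
By Lemma \ref{fk} and induction, on $i$ and then on $j$, every $v_{ij}$ is
controlled.

Third, let $\Sc_r$ be the space of smooth functions $u$ such that
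$D^l\partial_x^i\partial_w^ju$ is controlled for all $i,j$ and all $l\le r$. It
contains $\Sc$. It is closed under $\partial_x$ and $\partial_w$, and under
multiplication by $x$ and by smooth functions of $\varphi$. We have just shown
that $f\in\Sc_0$. Suppose that $f\in\Sc_r$. The equation can be written
\[ Df=f_x+\alpha f_{ww}+(x+1)f_w-g, \]
so $Df\in\Sc_r$. For $j\ge1$,
\[ D\partial_w^jf=\partial_w^jDf-2j\sin\varphi\cos\varphi\,D\partial_w^{j-1}f
-j(j-1)\partial_w^{j-1}f. \]
Induction on $j$ gives $D\partial_w^jf\in\Sc_r$ for all $j$. Thus
$f\in\Sc_{r+1}$. This holds for every $r$, so $f\in\Sc$.
\end{proof}

Fix a smooth $\rho(x)\in[0,1]$ which is $0$ for $x\le1$ and $1$ for $x\ge2$.
Put $\kappa(x,w)=\rho(x)\sigma(z)$.

\begin{cor} \label{H}
The functions $H-\kappa$, $\partial_xH$ and $DH$ belong to $\Sc$.
\end{cor}

\begin{proof}
The derivatives of $\sigma$ are $O(e^{-|z|})$, and $|w|\le|z|+\sqrt{x_+}$. So
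$\partial_x\kappa$ and $D\kappa$ belong to $\Sc$, and hence so does $\A\kappa$.
By Theorem \ref{bv}, $\kappa(s,\xi_s)$ tends to $1$ if there is no explosion,
and tends to $0$ at an explosion. Dynkin's formula gives
$H-\kappa=E\int_x^\tau\A\kappa(s,\xi_s)\,ds$. Now apply Proposition
\ref{solve}.
\end{proof}

\section{Stein's method and the Baik-Deift-Johansson theorem} \label{proof}

We now compare the queue with the diffusion. Use the coordinates
\begin{equation} \label{coords}
\e=\Big(\frac2{\alpha(m+1)}\Big)^{2/3},\qquad
x=\frac{1-\alpha\e^3n}{\e},\qquad w=\e^{-1/2}-\alpha\e k.
\end{equation}
The empty queue has $w=\e^{-1/2}$, and overflow occurs at $w=-\e^{-1/2}$.
After all rates in (\ref{queue}) are multiplied by $\e$, the generator is
\begin{align*}
\A_\e f&=\frac{1-\e x}{\alpha\e^2}\big[f(x+\alpha\e^2,w-\alpha\e)-f(x,w)\big]\\
&\quad+\frac{1-\e w^2}{\alpha\e^2}\big[f(x,w+\alpha\e)-f(x,w)\big].
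\end{align*}
In the Taylor expansion the terms of order $\e^{-1}$ cancel. Thus formally
$\A_\e=\sum_{j\ge0}\e^j\A_j$, where $\A_0=\A$ and
\[ \A_1=-x\partial_x-\frac\alpha2(x+w^2)\partial_w^2
-\alpha\partial_x\partial_w. \]

\begin{lemma} \label{taylor}
Suppose that $\partial_xf$ and $Df$ belong to $\Sc$. Then $\A_jf\in\Sc$ for all
$j$. For each $K$, uniformly in $x$, $w$ and $0<\e\le1$,
\[ \A_\e f=\sum_{j<K}\e^j\A_jf+O\big(\e^K(1+|x|)^C\big). \]
\end{lemma}

\begin{proof}
Each $\A_j$ is a linear combination of the operators
$\partial_x^i\partial_w^l$ and $x\partial_x^i\partial_w^l$ with $i+l\ge1$, and
$w^2\partial_w^l$ with $l\ge1$. All of these send $f$ into $\Sc$. The Taylor
remainders are bounded by the same expressions at points within bounded
distance of $(x,w)$.
\end{proof}

It is essential here that $w^2$ occurs only together with a derivative in $w$.
This makes the expansion uniform all the way to the empty queue.

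Put $H_0=H$. By Corollary \ref{H}, Lemma \ref{taylor} and Proposition
\ref{solve}, we can define $H_1,H_2,\ldots\in\Sc$ by the Stein equations
\begin{equation} \label{correctors}
\A H_j=-\sum_{i=1}^j\A_iH_{j-i}.
\end{equation}

Put $Y=\log^3(1/\e)$. Call a quantity {\it negligible} if it is $O(\e^r)$ for
every $r$. For instance $Y^Ce^{-c\sqrt Y}$ is negligible. The next lemma says
that the fate of the queue is decided by the time $x$ reaches $2Y$.

\begin{lemma} \label{decided}
The following have negligible probability, uniformly in the starting state.
\begin{enumerate}
\item The queue overflows, when it is started with $x\ge Y$ and $w\ge0$.
\item The queue stays in the region $-\e^{-1/2}<w<0$ until $x\ge2Y$, when it
is started with $Y\le x\le Y+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\e$ is small. For part 1, note that $x$ never decreases.
In the band $-\sqrt Y/2\le w<0$, the ratio of the arrival rate to the service
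rate is
\[ \frac{1-\e x}{1-\e w^2}\le r:=1-\frac{\e Y}2. \]
So $r^{-k}$ is a supermartingale in the band. After an entrance from $w\ge0$,
the chance of leaving the band on the other side is therefore at most
$r^{\sqrt Y/(2\alpha\e)-1}\le2e^{-Y^{3/2}/(4\alpha)}$. Each such entrance uses
an arrival, and there are at most $1/(\alpha\e^3)$ arrivals. A union bound
proves part 1.

For part 2, let $\chi(z)=1+(1+z^2)^{-1/2}$. Consider states with
$Y\le x\le2Y$ and $w<0$, so that $z<\sqrt x$. Taylor's formula gives
\[ \A_\e\chi=z(2\sqrt x-z)\chi'+\frac\alpha2(2-\e x-\e w^2)\chi''
+O(x^{-1/2}+\e). \]
The first term is nonpositive, and the coefficient of $\chi''$ lies in
$[\alpha/4,\alpha]$. If $|z|\le1/2$, then $\chi''\le-c$. If $|z|\ge1/2$, the
first term is at most $-c(\sqrt x+|z|)/|z|$, while $|\chi''|\le C/|z|$. In both
cases $\A_\e\chi\le-c$.

Since $\A_\e(e^{\delta x}\chi)=e^{\delta x}(\A_\e\chi+O(\delta))$, the process
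$e^{\delta x}\chi$ is a supermartingale in this region for a small fixed
$\delta>0$. As $1\le\chi\le2$, the probability in part 2 is at most
$2e^{-\delta(Y-1)}$.
\end{proof}

The following proposition is the Stein's method estimate. By Proposition
\ref{spike}, it also covers growth that starts from a row of any length
$k\le m$.

\begin{prop} \label{compare}
Let $K\ge1$. As $m\to\infty$, uniformly over states with $0\le k\le m$ and
$|x|\le Y$,
\[ q(n,k)=\sum_{j<K}\e^jH_j(x,w)+O(\e^KY^C). \]
\end{prop}

\begin{proof}
Let $\tilde H$ denote the sum. Lemma \ref{taylor} and (\ref{correctors}) give
$|\A_\e\tilde H|\le C\e^K(1+|x|)^C$, while $\A_\e q=0$ before overflow. Stop
the queue at the first time $T$ at which one of the following occurs:
\begin{enumerate}
\item it overflows;
\item $x\ge Y$ and $w\ge0$;
\item $x\ge2Y$.
\end{enumerate}
Before time $T$ we have $\A_\e x=1-\e x\ge1/2$, so $ET\le CY$. By Dynkin's
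formula, the initial value of $q-\tilde H$ differs from its expected value at
time $T$ by $O(\e^KY^C)$. It remains to show that this expected value is
negligible. Recall that $\tilde H-\kappa$ is bounded by $C(1+|x|)^CV^\gamma$,
uniformly in $\e$.

In case (1), $q=0$ and $z\le-\e^{-1/2}+\sqrt{2Y+1}$. So $V$, $\kappa$ and
$\tilde H$ are negligible. In case (2), $V$ and $1-\kappa$ are
$O(e^{-\sqrt Y/4})$, so $1-\tilde H$ is negligible. So is $1-q$, by part 1 of
Lemma \ref{decided}. The event that case (3) occurs without (1) or (2) has
negligible probability by part 2 of that lemma, and on this event
$|q-\tilde H|\le CY^C$.
\end{proof}

The first Stein equation can be solved in closed form. Subscripts $x,w$ denote
partial derivatives.

\begin{prop} \label{first}
\[ H_1=\frac\alpha{10}wH_{ww}+\frac15xwH_w+\frac25x^2H_x
-\frac{3\alpha}5H_{xx}-\frac{3\alpha+1}{10}H_w. \]
\end{prop}

\begin{proof}
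The equation $\A H=0$ and its derivative in $w$ give
\[ w^2H_w=H_x+\alpha H_{ww}+xH_w,\qquad
w^2H_{ww}=H_{xw}+\alpha H_{www}+xH_{ww}-2wH_w. \]
Using these, one computes
\begin{align*}
\A(wH_{ww})&=3H_{xw}+5\alpha H_{www}+4xH_{ww}-4wH_w,\\
\A(xwH_w)&=wH_w+xH_x+3\alpha xH_{ww}+2x^2H_w,\\
\A(x^2H_x)&=2xH_x-x^2H_w,\\
\A H_{xx}&=-2H_{xw},\\
\A H_w&=2wH_w.
\end{align*}
Combining these five lines with the stated coefficients gives
\[ xH_x+\alpha xH_{ww}+\frac{3\alpha}2H_{xw}+\frac{\alpha^2}2H_{www}
-\alpha wH_w, \]
which is $-\A_1H$. The stated function lies in $\Sc$ by Corollary \ref{H}. So it
equals $H_1$, by the uniqueness in Proposition \ref{solve}.
\end{proof}

We can now prove Theorem \ref{main}.

\begin{proof}
By enlarging the constant we may assume that $n$ is large. Put
$\eta=N^{-1/6}$ and $\delta=\frac12\eta^2(t+\eta)$, so that
$\alpha(m+1)=2\eta^{-3}(1+\delta)$. At the state $(n,0)$ the coordinates
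(\ref{coords}) are given, with $u=1/w=\e^{1/2}$, by
\begin{align*}
u&=\eta(1+\delta)^{-1/3}=\eta-\tfrac16t\eta^3+\cdots,\\
x&=\eta^{-2}\big[(1+\delta)^{2/3}-(1+\delta)^{-4/3}\big]
=t+\eta-\tfrac5{12}t^2\eta^2-\tfrac56t\eta^3+\cdots.
\end{align*}
These are power series in $\eta$ whose coefficients are polynomials in $t$.

Suppose first that $|t|\le(\log N)^3/100$. Then $|x|\le Y$, so Theorem
\ref{exact} and Proposition \ref{compare} give
\[ P(\lambda_1\le m)=\sum_{j<K}u^{2j}H_j(x,1/u)+O(\eta^{2K}\log^CN). \]
Each $H_j(x,1/u)$ is smooth up to $u=0$, with bounded derivatives. Taylor
expansion at $(x,u)=(t,0)$ therefore gives, for every $J$,
\[ P(\lambda_1\le m)=F(t)+\sum_{j=1}^JQ_j(t)\eta^j+O(\eta^{J+1}\log^CN). \]
Each $Q_j$ is a finite sum of polynomials in $t$ multiplied by values at
$(t,0)$ of derivatives of the $H_i$, and $H_0$ never occurs undifferentiated.
Hence $Q_j$ is a Schwartz function. Expanding one step further removes the
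logarithm from the error.

At the two ends of this range of $t$, the function $F+\sum_jQ_j\eta^j$ is
negligibly close to $0$ and to $1$, by Corollary \ref{H}. It stays so beyond
them. Since $P(\lambda_1\le m)$ is monotone in $m$, the bound extends to all
$m$.

It remains to find $Q_1,Q_2,Q_3$. In the variable $u$,
\[ \A=\partial_x+\partial_u-xu^2\partial_u+\alpha(u^2\partial_u)^2. \]
Put $y=x-u$. Comparing powers of $u$ in $\A H=0$, and then using Proposition
\ref{first}, gives
\begin{align*}
H&=F(y)-\tfrac13u^3yF'(y)+O(u^4),\\
H_1&=\tfrac25y^2F'(y)-\tfrac{3\alpha}5F''(y)+uyF'(y)+O(u^2).
\end{align*}
Thus
\[ H+u^2H_1=F(y)+u^2\Big(\tfrac25y^2F'(y)-\tfrac{3\alpha}5F''(y)\Big)
+\tfrac23u^3yF'(y)+O(u^4). \]
Finally, $y=t-\frac5{12}t^2\eta^2-\frac23t\eta^3+O(\eta^4)$ and
$u^2=\eta^2+O(\eta^4)$. Substituting gives $Q_1=Q_3=0$ and
$Q_2=(\frac25-\frac5{12})t^2F'-\frac{3\alpha}5F''$, as claimed.
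\end{proof}

\section{A local limit theorem and asymptotics of moments} \label{moments}

The error in Theorem \ref{main} is uniform and can be made smaller than any
power of $n$. So one may take differences in $m$, or sum over $m$. We record
the first terms of the resulting expansions. Let $\mu_j=\int t^j\,dF(t)$, and
recall that $N=\alpha n$.

\begin{cor} \label{local}
Uniformly in $m$, with $s=t(m)-\frac\alpha2N^{-1/6}$,
\[ P(\lambda_1=m)=\frac{\alpha}{N^{1/6}}F'(s)
+\frac{\alpha}{N^{1/2}}\Big(Q_2'(s)+\frac{\alpha^2}{24}F'''(s)\Big)
+O(N^{-5/6}). \]
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $J=4$ to $m$ and to $m-1$. Subtract, and expand
about the midpoint $s$.
\end{proof}

\begin{cor} \label{meanvar}
For every $\alpha>0$,
\begin{align*}
E(\alpha\lambda_1)&=2\sqrt N+\mu_1N^{1/6}+1-\frac\alpha2
+\frac{\mu_2}{60}N^{-1/6}+O(N^{-1/2}),\\
\mathrm{Var}(\alpha\lambda_1)&=(\mu_2-\mu_1^2)N^{1/3}
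+\frac{\mu_3-\mu_1\mu_2}{30}-\frac{6\alpha}5+\frac{\alpha^2}{12}+O(N^{-1/3}).
\end{align*}
\end{cor}

\begin{proof}
Let $\eta=N^{-1/6}$. The variable $T=t(\lambda_1)$ lies on a lattice of spacing
$h=\alpha\eta$, and $|T|\le CN$. Let $G=F+\sum_{j=2}^JQ_j\eta^j$. By Theorem
\ref{main}, the event $|T|>\log^3N$ has negligible probability. The remaining
range contains $O(\eta^{-1}\log^3N)$ lattice points. So for any polynomial
$\psi$,
\[ E\psi(T)=\sum_m\psi(t(m))\big[G(t(m))-G(t(m)-h)\big]+O(\eta^{J-1}). \]
The Schwartz seminorms of $G'$ are bounded uniformly in $n$. By Poisson
summation, the sum differs negligibly from
\[ \frac1h\int\psi(t)\big[G(t)-G(t-h)\big]\,dt
=\int G'(s)\int_0^1\psi(s+hv)\,dv\,ds. \]
Integration by parts gives $\int sQ_2'(s)\,ds=\mu_2/60$ and
$\int s^2Q_2'(s)\,ds=\mu_3/30-6\alpha/5$. Taking $J=5$ and recalling that
$Q_3=0$, we obtain
\begin{align*}
ET&=\mu_1+\frac h2+\frac{\mu_2}{60}\eta^2+O(\eta^4),\\
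\mathrm{Var}(T)&=\mu_2-\mu_1^2+\frac{h^2}{12}
+\Big(\frac{\mu_3-\mu_1\mu_2}{30}-\frac{6\alpha}5\Big)\eta^2+O(\eta^4).
\end{align*}
The result follows since $\alpha\lambda_1=2\sqrt N+1-\alpha+T/\eta$.
\end{proof}

Remarks:
\begin{enumerate}
\item For $\alpha=1$, Corollary \ref{meanvar} gives the mean and variance of
the length of the longest increasing subsequence. Expansions of these
quantities were derived in \cite{Bo1} under the hypothesis mentioned in the
introduction, together with an assumption on the tails.
\item Transposing partitions carries Jack measure with parameter $\alpha$ to
Jack measure with parameter $1/\alpha$. So all of our results hold for the
first column, with $\alpha$ replaced by $1/\alpha$.
\end{enumerate}

\end{document}
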